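\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\tN}{\widetilde N}
\newcommand{\tK}{\widetilde K}
\newcommand{\ts}{\widetilde\sigma}
\newcommand{\be}{\mathbf e}
\newcommand{\norm}[2]{\|#1\|_{#2}}
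\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Scattering for mass-critical Hamiltonian Schr\"odinger systems on $\R^2$ without Galilean or gauge invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finite systems $\ii\partial_tu_j+\kappa_j\Delta u_j=\partial_{\bar z_j}W(u)$ on $\R^2$, where the $\kappa_j$ are arbitrary positive numbers and $W$ is an arbitrary nonnegative real quartic form. We prove that the spacetime $L^4$ norm of a solution is bounded in terms of its $L^\infty_tL^2_x$ norm. No phase invariance of $W$ and no symmetry of the data are assumed.

If the system conserves a positive mass, it follows that every $L^2$ solution is global and scatters, and the sign of $W$ is necessary for this conclusion. The case of equal $\kappa_j$ and $W$ of bidegree $(2,2)$ is a recent theorem of Wang~\cite{Wang}, which contains Dodson's theorem~\cite{Dodson} for the cubic equation. The systems treated here generally have neither Galilean nor pseudoconformal symmetry. The proof rests on a long-time Strichartz estimate that does not use conservation of mass, and on two successive virial arguments.
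\end{abstract}

\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Cubic Hamiltonian systems in the plane}
Let $\kappa_1,\dots,\kappa_m>0$, and let $W:\C^m\to\R$ be a quartic form, that is, a homogeneous polynomial of degree four in $\re z$ and $\im z$. We study
\begin{equation}\label{sys}
\ii\partial_tu_j+\kappa_j\Delta u_j=F_j(u),\qquad F_j:=\partial_{\bar z_j}W,\qquad j=1,\dots,m,
\end{equation}
for $x\in\R^2$. Put $\kappa=\operatorname{diag}(\kappa_j)$ and $S(t)=e^{\ii t\kappa\Delta}$. A solution on an interval $I$ belongs to $C(I;L^2)$, lies in $L^4(J\times\R^2)$ for compact $J\subset I$, and satisfies the Duhamel formula. Solutions in $H^1$ conserve the energy and momentum
\[
E(u)=\sum_j\kappa_j\norm{\nabla u_j}2^2+\int W(u)\dd x,\qquad
\mathcal P(u)=\sum_j\im\int\bar u_j\nabla u_j\dd x .
\]
The map $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves \eqref{sys} and the $L^2$ norm, so $L^2$ is the critical space. In general the $L^2$ norm is not conserved, as for $\ii\partial_tu+\Delta u=(\re u)^3$. Our first result says that its growth is the only possible obstruction to scattering.

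\begin{theorem}[Spacetime bound and scattering criterion]\label{thm:main}
Assume $W\ge0$. There is a nondecreasing function $\Lambda:[0,\infty)\to[0,\infty)$, depending only on $\kappa$ and $W$, such that every solution of \eqref{sys} on an interval $I$ satisfies
\[
\norm u{L^4(I\times\R^2)}\le\Lambda(M)\qquad\text{whenever}\qquad\sup_{t\in I}\norm{u(t)}2^2\le M<\infty .
\]
Consequently, for a maximal solution on $(T_-,T_+)$, the following are equivalent:
\begin{itemize}
\item[(i)] $\limsup_{t\uparrow T_+}\norm{u(t)}2<\infty$;
\item[(ii)] $T_+=\infty$, and $\norm{u(t)-S(t)u_+}2\to0$ as $t\to\infty$ for some $u_+\in L^2$.
\end{itemize}
The same holds at $T_-$.
\end{theorem}

\begin{remark}
Consider any system $\partial_tv=\mathbb J(-\mathbb K\Delta v+\nabla V(v))$ with values in $\R^{2m}$, where $\mathbb J$ is invertible and antisymmetric, $\mathbb K$ is symmetric and positive definite, and $V\ge0$ is a quartic form. By Williamson's normal form~\cite{Wil}, a linear change of unknowns reduces it to \eqref{sys}. Theorem~\ref{thm:main} therefore covers all such systems.
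\end{remark}

\subsection{Systems with a conserved mass}
Suppose that there are $q_1,\dots,q_m>0$ such that
\begin{equation}\label{charge}
W(e^{\ii q_1\vartheta}z_1,\dots,e^{\ii q_m\vartheta}z_m)=W(z)\qquad(\vartheta\in\R).
\end{equation}
Then $\sum_jq_j\norm{u_j}2^2$ is conserved, and the result is unconditional. We call $W$ \emph{resonant} if \eqref{charge} holds with $q_j=1/\kappa_j$. This is the mass-resonance condition, under which \eqref{sys} is Galilean invariant. We assume no relation between the $q_j$ and the $\kappa_j$.

\begin{theorem}[Arbitrary dispersion coefficients]\label{thm:mass}
Assume \eqref{charge}. If $W\ge0$, then for every $s\ge0$ and $u_0\in H^s(\R^2;\C^m)$ there is a unique global solution
\[
u\in C(\R;H^s)\cap L^\infty(\R;H^s)\cap L^4(\R;W^{s,4})
\]
with $u(0)=u_0$. It depends continuously on $u_0$, scatters in $H^s$ in both time directions, and satisfies $\norm u{L^4(\R\times\R^2)}\le C(\norm{u_0}2)$.

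If $W$ takes a negative value, then some $u_0\in C_c^\infty$ generates a solution that scatters in neither time direction.
\end{theorem}

\begin{corollary}\label{cor}
Global well-posedness and scattering in $H^s(\R^2)$, $s\ge0$, hold for the following systems.
\begin{itemize}
\item[(a)] $\ii\partial_tu_j+\kappa_j\Delta u_j=\sum_l\beta_{jl}|u_l|^2u_j$, for all $\kappa_j>0$ and all real symmetric $\beta$ with $\sum\beta_{jl}r_jr_l\ge0$ on $[0,\infty)^m$.
\item[(b)] For every $\nu>0$, the defocusing, scale-invariant form of the third-harmonic system of~\cite{OP}:
\[
\ii u_t+\Delta u=\bigl(\tfrac19|u|^2+2|v|^2\bigr)u+\tfrac13\bar u^2v,\qquad
\ii\nu v_t+\Delta v=\bigl(9|v|^2+2|u|^2\bigr)v+\tfrac19u^3 .
\]
\end{itemize}
\end{corollary}

The system in (b) is resonant only for $\nu=3$.

\begin{remark}
Three questions are left open. Our function $\Lambda$ is not explicit. Without \eqref{charge}, we do not decide whether the $L^2$ norm can be unbounded. We also do not treat dispersions $\operatorname{div}(A_j\nabla)$ with nonproportional matrices $A_j$.
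\end{remark}

\subsection{Earlier results and the contribution of the paper}
Dodson~\cite{Dodson} proved large-data scattering in $L^2(\R^2)$ for the defocusing cubic equation. His method was extended to particular systems in~\cite{YZ,CGHY}. Wang~\cite[Theorem~1.5]{Wang} found a direct argument that applies to every nonnegative $W$ of bidegree $(2,2)$ when all $\kappa_j=1$. That is the case $\kappa_j=q_j=1$ of Theorem~\ref{thm:mass}, except that~\cite{Wang} does not give a spacetime bound uniform on bounded subsets of $L^2$.

Wang's proof uses three features that \eqref{sys} lacks: conservation of mass, the proportionality of mass current and momentum density behind the Planchon--Vega identity~\cite{PV}, and the pseudoconformal transformation.

The closest results without Galilean invariance concern quadratic systems. For the mass-critical one on $\R^4$, Inui--Kishimoto--Nishimura~\cite{IKN} obtained scattering below the ground state assuming either mass resonance or radial symmetry. Inui--Nishimura~\cite{IN} removed both assumptions for the $\dot H^{1/2}$-critical system on $\R^5$ with $H^1$ data. They used Pausader's virial identity in a direction orthogonal to the momentum~\cite{Pau}, and our proof ends with the same device. It needs a finite conserved momentum, which an $L^2$ solution need not have. Much of our work goes into producing a finite-energy solution to which it applies. We know of no earlier large-data $L^2$ scattering theorem for \eqref{sys} in the nonresonant case.

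We borrow several other ideas. The reduction to a minimal solution follows~\cite{KM,TVZ}, and large boosts lead to an averaged equation as in~\cite{KKSV}. Induction on frequency over long intervals, the dichotomy of Section~\ref{sec:rigid}, and the smoothing of the frequency scale are due to Dodson~\cite{Dodson,DodsonF}. The band-limited virial weight, Lemma~\ref{lem:comm}, and the idea of applying a monotonicity formula to a \emph{forced} wave come from~\cite{Wang}. Following mass across moving lines goes back to Martel--Merle~\cite{MM}.

\subsection{Road map of the proofs}
\textit{A minimal solution.} If Theorem~\ref{thm:main} fails, there is a solution that is compact modulo symmetries. Its lifespan splits into intervals $I_k$ of unit $L^4$ norm and length $N_k^{-2}$, with $N_k\le1$ for $k\ge0$. Large boosts replace $W$ by a nonnegative resonant potential, so we treat resonant systems first.

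\textit{High frequencies.} A high-frequency wave travels much faster than the low-frequency part of the solution. We show that the low-frequency mass met along any fast curve is bounded, although mass may be created on the way. Maximizing over such curves gives a weight that increases along the wave. This controls frequencies above $N$ on any time interval with $\sum N_k\ll N$.

\textit{Rigidity.} If $\sum_kN_k<\infty$, the solution is in $H^1$ and has zero energy. Otherwise we use a virial identity with a slowly varying radius. In the resonant case it gives a contradiction. In the nonresonant case it has no sign, but it bounds the kinetic energy on average. This yields solutions of unit energy that pass through $\ell$ intervals $I_k$ in time $O(\ell)$. The orthogonal virial identity excludes them.

\subsection{Organization of the proofs}
Section~\ref{sec:tools} recalls the linear and local theory. Section~\ref{sec:min} constructs the minimal solution, Section~\ref{sec:long} estimates its high frequencies, and Section~\ref{sec:rigid} excludes it. The stated results are deduced in Section~\ref{sec:end}.

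\medskip\noindent\textbf{Notation.}
\begin{itemize}
\item $L^p(J)$ stands for $L^p(J\times\R^2)$, and $\norm g{X(J)}=\norm g{L^\infty(J;L^2)}+\norm g{L^4(J)}$.
\item The frequency variable is $\zeta$. A function \emph{has frequencies at most $N$} if its spatial Fourier transform is supported in $[-N,N]^2$.
\item Implicit constants may depend on $\kappa$, $W$, fixed cutoffs, and the objects $M_c$ and $\cK$ of Section~\ref{sec:min}.
\end{itemize}

\section{Analytic tools and local solutions}\label{sec:tools}

Fix an even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Put $P_N=\chi(D_1/N)\chi(D_2/N)$ and $Q_N=1-P_N$. The operators $P_N$, $Q_N$ and $N^{-1}\nabla P_N$ are convolutions with measures of bounded total variation. Their kernels decay rapidly, so they are also bounded on $L^p(\mathsf w\dd x)$ for weights with $\mathsf w(x+x')\lesssim\langle Nx'\rangle^4\mathsf w(x)$.

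\subsection{Linear estimates}
If $(\ii\partial_t+\kappa\Delta)g=G$ and $g(t_0)=f$, the Strichartz estimate~\cite{KT} gives
\begin{equation}\label{str}
\norm g{X(J)}\lesssim\norm f2+\norm G{L^{4/3}(J)} .
\end{equation}

\begin{lemma}\label{lem:compact}
Let $\mathcal D$ consist of the functions $\mathbf 1_J(t)g$, where $J$ is an interval and $g$ is as above with $\norm f2+\norm G{L^{4/3}(\R)}\le1$. Then $\mathcal D$ is precompact in $L^p_{\rm loc}(\R^3)$ for $1\le p<4$. Moreover, if $G\in L^{4/3}(\R)$ and $\varphi_n(t,x)$ are real affine functions with $|\nabla\varphi_n|\to\infty$, then
\begin{equation}\label{osc}
\Bigl\|\int_0^tS(t-s)\bigl[e^{\ii\varphi_n}G\bigr](s)\dd s\Bigr\|_{X(\R)}\longrightarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
Local smoothing~\cite{CS} bounds $S(t)f$ in $L^2_{\rm loc}(\R;H^{1/2}_{\rm loc})$. Since $4/3<2$, the Christ--Kiselev lemma~\cite{CK} gives the same bound for $g$. Also $\partial_tg$ is bounded in $L^{4/3}_{\rm loc}(\R;H^{-2})$. The Aubin--Lions lemma gives precompactness in $L^2_{\rm loc}$. The $L^4$ bound extends it to $p<4$ and allows the factors $\mathbf 1_J$.

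For \eqref{osc}, we may assume $G\in C_c^\infty$ by \eqref{str}. By duality the norm is at most $C\sup_{g\in\mathcal D}|\iint e^{\ii\varphi_n}G\cdot\bar g|$. This tends to zero by precompactness and the Riemann--Lebesgue lemma.
\end{proof}

We use the inverse Strichartz inequality \cite[Proposition~4.25]{KV} in the following form.

\begin{proposition}\label{prop:inv}
Let $f_n$ be bounded in $L^2(\R^2)$, with $\inf_n\norm{e^{\ii t\Delta}f_n}{L^4(\R)}>0$. Along a subsequence there are $\lambda_n>0$, $s_n\in\R$ and $y_n,\zeta_n\in\R^2$ such that $e^{\ii s_n\Delta}[e^{-\ii x\cdot\zeta_n}\lambda_nf_n(\lambda_nx+y_n)]$ has a nonzero weak limit.
\end{proposition}

\subsection{Boosts and local theory}
For $\xi\in\R^2$ put $\varphi=x\cdot\xi+t|\xi|^2$ and
\[
(\cG_\xi u)_j(t,x)=e^{-\ii\varphi/\kappa_j}u_j(t,x+2t\xi).
\]
If $u$ solves \eqref{sys}, then $\cG_\xi u$ solves the system with potential
\begin{equation}\label{avg}
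W(e^{\ii\varphi/\kappa_1}z_1,\dots,e^{\ii\varphi/\kappa_m}z_m)=W^\sharp(z)+\sum_{\alpha\ne0}e^{\ii\alpha\varphi}W^\alpha(z).
\end{equation}
The sum is finite and is obtained by grouping monomials. The form $W^\sharp$ is resonant, and $W$ is resonant exactly when $W=W^\sharp$. Since $W^\sharp$ is the mean of the left side over $\varphi\in\R$, it is nonnegative when $W$ is.

The next lemma is the standard local theory; see \cite[Chapter~3]{Tao} and \cite[Section~3]{KV}. Parts (a) and (b) use only \eqref{str} and the bound $|F(z)-F(z')|\lesssim(|z|^2+|z'|^2)|z-z'|$, applied on subintervals of small $L^4$ norm. They therefore hold for the systems with potential \eqref{avg}, uniformly in $\xi$. Part (c) also uses the fractional Leibniz rule, as in \cite[Remark~1.3]{Wang}.

\begin{lemma}\label{lem:local}
\begin{itemize}
\item[(a)] Every $f\in L^2$ generates a unique maximal solution $u_f$. Its $L^4([0,T_+))$ norm is finite if and only if $T_+=\infty$ and $S(-t)u_f(t)$ converges in $L^2$ as $t\to\infty$. There is $\varepsilon_*>0$ such that $\norm{S(t)f}{L^4(\R)}\le\varepsilon_*$ implies $\norm{u_f}{L^4(\R)}\le2\varepsilon_*$, and $\norm f2\le\varepsilon_*$ implies $\sup_t\norm{u_f(t)}2\le2\norm f2$. In particular,
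\begin{equation}\label{lower}
\inf_t\norm{u_f(t)}2\ge\min\{\varepsilon_*,\tfrac12\norm f2\}.
\end{equation}
\item[(b)] Suppose $\tilde u=S(t)f-\ii\int_0^tS(t-s)F(\tilde u)\dd s+e$ on $J\ni0$, with $\norm{\tilde u}{L^4(J)}\le A$. If $\norm e{X(J)}$ is small enough in terms of $A$, then $u_f$ exists on $J$ and $\norm{u_f-\tilde u}{X(J)}\le C(A)\norm e{X(J)}$.
\item[(c)] For \eqref{sys}, if $f\in H^s$ and $\norm{u_f}{L^4(J)}<\infty$, then $u_f\in(C\cap L^\infty)(J;H^s)\cap L^4(J;W^{s,4})$, with continuous dependence on $f$. Scattering then holds in $H^s$ at each infinite endpoint of $J$. If $s\ge1$, then $E$ and $\mathcal P$ are conserved.
\end{itemize}
\end{lemma}

\section{A minimal solution}\label{sec:min}

Let $W\ge0$. Define $\Lambda(M)$ as the supremum of $\norm u{L^4(J)}$ over solutions on compact intervals $J$ with $\sup_J\norm{u(t)}2^2\le M$. It is finite for small $M$. In Sections~\ref{sec:min}--\ref{sec:rigid} we derive a contradiction from the following assumption:
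\begin{equation}\label{hyp}
\begin{gathered}
M_c:=\sup\{M:\Lambda(M)<\infty\}<\infty,\\
\text{and either $W$ is resonant or Theorem~\ref{thm:main} holds for $W^\sharp$.}
\end{gathered}
\end{equation}
By a \emph{symmetry} we mean a map
\[
T_{\lambda,y,\xi}f=\bigl(e^{-\ii x\cdot\xi/\kappa_j}\lambda f_j(\lambda x+y)\bigr)_j ,
\]
where $\xi=0$ is required if $W$ is not resonant.

\begin{lemma}\label{lem:PS}
Let $u_n$ be solutions on compact intervals $J_n\ni0$. Suppose that
\[
\limsup_n\sup_{J_n}\norm{u_n(t)}2^2\le M_c,\qquad\norm{u_n}{L^4(J_n\cap\{\pm t\ge0\})}\to\infty\quad\text{for both signs.}
\]
Then, after applying symmetries, a subsequence of $u_n(0)$ converges in $L^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}(a), Proposition~\ref{prop:inv} applies to some component of $u_n(0)$. After rescaling and translating, we obtain $v_n=\cG_{\xi_n}u_n$ with $S(s_n)v_n(0)\rightharpoonup\phi\ne0$. Bounded parameters can be absorbed into $\phi$ and the translations. We may thus assume that $s_n=0$ or $s_n\to\pm\infty$, and that $\xi_n=0$ or $|\xi_n|\to\infty$. The case $s_n\to+\infty$ is treated like $s_n\to-\infty$, using negative times, so we omit it.

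Let $F^n$ be the nonlinearity in the equation for $v_n$. Let $F^\infty$ be $F$ if $\xi_n=0$, and $\partial_{\bar z}W^\sharp$ otherwise. By \eqref{avg}, $F^n-F^\infty$ is a finite sum of cubic polynomials with oscillating factors as in \eqref{osc}. Define $U_n=S(t-s_n)\phi$ if $s_n\to-\infty$. If $s_n=0$, let $U_n=U$ be the solution with nonlinearity $F^\infty$ and datum $\phi$.

Fix $A>0$ and choose $J_n'=[0,T_n]$ with $\norm{v_n}{L^4(J_n')}=A$. Put $r_n=v_n-U_n$. We claim that, along a subsequence, $r_n$ is bounded in $L^4(J_n')$ and satisfies the Duhamel formula for $F^n$ with an error $e_n$, where
\begin{equation}\label{claim}
\norm{e_n}{X(J_n')}\to0,\qquad\sup_{t\in J_n'}|\langle r_n(t),U_n(t)\rangle|\to0 .
\end{equation}

If $s_n\to-\infty$, then $\norm{U_n}{L^4(J_n')}\to0$. This gives the first limit. The second follows from
\[
\langle r_n(t),U_n(t)\rangle=\langle S(s_n)v_n(0)-\phi,\phi\rangle+O\bigl(A^3\norm{U_n}{L^4(J_n')}\bigr).
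\]

Let $s_n=0$, and assume $T_n\to T\in[0,\infty]$. By Lemma~\ref{lem:compact}, $\mathbf 1_{J_n'}v_n$ converges in $L^3_{\rm loc}$ to some $V\in L^4$. Hence $\mathbf 1_{J_n'}F^n(v_n)\rightharpoonup F^\infty(V)$ in $L^{4/3}$. The Duhamel formula and uniqueness give $V=U$ on $[0,T)$. So $U$ has finite $L^4$ norm on an interval containing $J_n'$ for large $n$, and $\mathbf 1_{J_n'}r_n\to0$ in $L^3_{\rm loc}$. Approximating $U$ in $L^4$ by $C_c^\infty$ functions, we find
\[
\bigl\||U|^2|r_n|+|U||r_n|^2\bigr\|_{L^{4/3}(J_n')}\to0 .
\]
Together with \eqref{osc}, applied to $F^n(U)-F^\infty(U)$, this gives the first limit in \eqref{claim}. Next, $r_n(0)\rightharpoonup0$ and $\mathbf 1_{J_n'}(F^n(v_n)-F^\infty(U))\rightharpoonup0$. Therefore $\sup_{J_n'}|\langle S(-t)r_n(t),f\rangle|\to0$ for each $f\in L^2$. Since $S(-t)U(t)$ stays in a compact set, the second limit follows.

By Lemma~\ref{lem:local}(b), the solution $\tilde r_n$ with nonlinearity $F^n$ and datum $r_n(0)$ satisfies $\norm{\tilde r_n-r_n}{X(J_n')}\to0$. Thus
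\begin{equation}\label{pyth}
\norm{U_n(t)}2^2+\norm{\tilde r_n(t)}2^2\le M_c+o(1)\qquad(t\in J_n').
\end{equation}
By \eqref{lower}, $\norm{U_n(t)}2^2\ge2c$ with $c>0$ independent of $A$. As $\tilde r_n$ is a boost of a solution of \eqref{sys}, its $L^4(J_n')$ norm is eventually at most $\Lambda(M_c-c)$. Hence
\[
\norm{U_n}{L^4(J_n')}\ge A-\Lambda(M_c-c)-o(1).
\]
Since $A$ is arbitrary, $s_n\to-\infty$ is impossible. By \eqref{hyp} and \eqref{pyth}, so is $|\xi_n|\to\infty$ when $W$ is not resonant. Thus $U$ solves \eqref{sys}.

Finally, suppose $\norm{r_n(0)}2$ were bounded below along a subsequence. Then \eqref{lower} and \eqref{pyth} would give $\norm U{L^4(J_n')}\le\Lambda(M_c-c')$ with $c'>0$ independent of $A$. This is also impossible, so $v_n(0)\to\phi$.
\end{proof}

Let $\cB$ be the set of $f$ such that $\sup_t\norm{u_f(t)}2^2\le M_c$ and $u_f$ has infinite $L^4$ norm in both time directions. For $u=u_f$ with $f\in\cB$, define times $t_k$, $k\in\mathbb Z$, by
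\[
t_0=0,\qquad I_k=[t_k,t_{k+1}],\qquad\norm u{L^4(I_k)}=1,
\]
and put $N_k=|I_k|^{-1/2}$.

\begin{proposition}\label{prop:min}
There is a compact set $\cK\subset\cB$, on which $t_1=1$, with the following property. For every solution $u$ with datum in $\cB$ there are $y_k,\xi_k\in\R^2$ such that $T_{1/N_k,\,y_k,\,\xi_k/N_k}u(t_k)\in\cK$ and
\begin{equation}\label{par}
N_{k+1}\sim N_k,\qquad|\xi_{k+1}-\xi_k|\lesssim N_k,\qquad\bigl|y_{k+1}-y_k-2\xi_k|I_k|\bigr|\lesssim N_k^{-1}.
\end{equation}
If $W$ is not resonant, then $\xi_k=0$. After replacing $W(z)$ by $W(\bar z)$ if necessary, one such solution has $N_k\le1$ for all $k\ge0$.
\end{proposition}

\begin{proof}
The definition of $M_c$ and a time translation provide a sequence as in Lemma~\ref{lem:PS}. Lemma~\ref{lem:local}(b) shows that its limit is in $\cB$ and that $\cB$ is closed. The set $\cB$ is invariant under the flow and the symmetries, and $0\notin\cB$. By Lemma~\ref{lem:PS}, every sequence in $\cB$ has a subsequence converging after symmetries.

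Put $\mathfrak g(f)=\max_j|\langle f_j,e^{-|x|^2}\rangle|$. Only $f=0$ has $\mathfrak g(Tf)=0$ for all symmetries $T$. So there is $c>0$ such that every $f\in\cB$ has an image with $\mathfrak g(Tf)\ge c$. Symmetries whose parameters leave every compact set tend weakly to zero. It follows that $\{f\in\cB:\mathfrak g(f)\ge c\}$ is compact. Each $t_k$ depends continuously on $f$ by Lemma~\ref{lem:local}(b). Rescaling every element so that $t_1=1$ gives $\cK$.

The family $\{u_f:f\in\cK\}$ is compact in $X([0,1])$. Thus the parameters of index $k$ and those of index $k+1$ both place $u(t_{k+1})$ in a fixed compact set not containing zero. The relative parameters are therefore bounded, which is \eqref{par}.

Take any such $u$. If $\sup_{k\ge0}N_k<\infty$, we rescale it. Otherwise choose $k_n\to\infty$ with $N_{k_n}=\max_{0\le k\le k_n}N_k$. The normalized data at $t_{k_n}$ have a limit point in $\cK$, whose solution $v$ has $N_k\le1$ for $k\le0$. We then pass to $\bar v(-t)$, which solves the system with potential $W(\bar z)$. This replacement preserves \eqref{hyp}.
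\end{proof}

Let $y(t)$ be piecewise linear with $y(t_k)=y_k$. By compactness and \eqref{par}, there is a bounded nonincreasing function $\omega$ with $\omega(\infty)=0$ such that, for $t\in I_k$,
\begin{equation}\label{tight}
\begin{gathered}
\norm{u(t)}{L^2(|x-y(t)|\ge r/N_k)}+\sum_j\norm{\widehat u_j(t)}{L^2(|\zeta-\xi_k/\kappa_j|\ge rN_k)}\le\omega(r),\\
|\dot y(t)|\lesssim|\xi_k|+N_k .
\end{gathered}
\end{equation}
In the resonant case, applying $\cG_\xi$ replaces $\xi_k$ by $\xi_k-\xi$.

\section{High frequencies on long time intervals}\label{sec:long}

In this section $u$ is any solution with datum in $\cB$. A \emph{window} $J$ is a finite union of consecutive intervals $I_k$. Sums and maxima over $J$ refer to these indices. Put $K(J)=\sum_JN_k$ and
\[
\norm g{Z(J)}=\norm g{X(J)}+\sup_{d\in\R^2}\bigl\||u(t,x+d)|\,|g(t,x)|\bigr\|_{L^2(J)},\qquad Z_N(J)=\norm{Q_Nu}{Z(J)}.
\]
Convolution with a finite measure is bounded in the $Z(J)$ norm. The norm is unchanged when $u$ and $g$ are rescaled or boosted together.

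\begin{proposition}\label{prop:step}
There are $C_0,\eta,L_0>0$ such that for each $0<L\le L_0$ there is $\delta>0$ with the following property. If
\begin{equation}\label{adm}
K(J)+\max_J|\xi_k|\le\delta N
\end{equation}
and $Z_{LN}(J)\le\eta$, then for either endpoint $t_*$ of $J$,
\begin{equation}\label{step}
Z_N(J)\le C_0\bigl(\norm{Q_Nu(t_*)}2+L^{1/2}Z_{N/4}(J)+Z_{LN}(J)^2\bigr).
\end{equation}
\end{proposition}

The next two subsections prove this. By scaling we take $N=1$, and we write
\[
w=P_Lu,\qquad r=Q_Lu,\qquad\kappa_*=\min_j\kappa_j .
\]
Implicit constants are independent of $L$, $\eta$ and $\delta$.

\subsection{Mass along fast curves}
Take a real even Schwartz function $\psi$ on $\R$ with $\widehat\psi$ supported in $[-\frac12,\frac12]$, normalized so that $\phi:=\psi^2*\langle\cdot\rangle^{-4}$ has integral one. Then $\phi\sim\langle\cdot\rangle^{-4}$, $|\phi'|\lesssim\phi$, and $\widehat\phi$ is supported in $[-1,1]$. Set
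\[
\phi_L(s)=L\phi(Ls),\qquad\sigma(t,s)=\int_{\R^2}\phi_L(x_1-s)|w(t,x)|^2\dd x .
\]
The identity $w=P_{2L}w$ and Cauchy--Schwarz give the first of the bounds
\begin{equation}\label{point}
|w(t,x)|^2\lesssim L\sigma(t,x_1),\qquad\sigma\lesssim L,\qquad\sigma(t,s+s')\lesssim\langle Ls'\rangle^4\sigma(t,s).
\end{equation}
The others follow from the size of $\phi$. A Lipschitz function $\gamma(t)$ is \emph{fast} if $\dot\gamma\ge\kappa_*$ a.e.\ or $\dot\gamma\le-\kappa_*$ a.e.

\begin{lemma}\label{lem:flux}
Under the hypotheses of Proposition~\ref{prop:step}, with suitable $\eta$, $L_0$ and $\delta$,
\[
\Gamma:=\sup_{\gamma\ \mathrm{fast}}\int_J\sigma(t,\gamma(t))\dd t\lesssim1 .
\]
\end{lemma}

\begin{proof}
Since $\sigma$ is bounded, the corresponding supremum over an initial segment of $J$ depends continuously on the segment. It therefore suffices to prove $\Gamma\lesssim1$ on any such segment, again denoted by $J$, assuming $L\Gamma\le\eta^4$. Choosing $L_0$ small in terms of $\eta$ then closes the argument. By reflection we may consider only $\dot\gamma\ge\kappa_*$.

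\textit{The flux identity.} Below, $\phi_L$ is evaluated at $x_1-\gamma(t)$. Put
\[
\theta(t,x)=\int_{-\infty}^{x_1-\gamma(t)}\phi_L(s)\dd s,\qquad\cF(f;I)=\int_I\dot\gamma\int\phi_L|f|^2\dd x\dd t .
\]
If $f$ has frequencies at most $8L$ and $(\ii\partial_t+\kappa\Delta)f=G$, then
\[
\frac{\dd}{\dd t}\int\theta|f|^2=-\dot\gamma\int\phi_L|f|^2+2\im\int\phi_L\,\bar f\cdot\kappa\partial_1f+2\im\int\theta\,\bar f\cdot G .
\]
The middle term is $O(L)\int\phi_L|f|^2$ and is absorbed for small $L$. Hence
\begin{equation}\label{flux}
\cF(f;I)\lesssim\sup_I\int\theta|f|^2+\int_I\int\theta|f||G| .
\end{equation}
The same holds with $1-\theta$ in place of $\theta$. We will show that $\cF(w;J)\lesssim1$, which proves the lemma.

\textit{Crossing the center.} Choose $r_0\ge1$ with $\omega(r_0)\le\eta$. Let $\varrho(t)$ be piecewise linear with $\varrho(t_k)=Cr_0/N_k$, where $C$ ensures $\varrho\ge r_0/N_k$ on $I_k$. By \eqref{par}, \eqref{tight} and \eqref{adm},
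\[
|\dot y|+|\dot\varrho|\lesssim r_0\delta,\qquad\varrho\ge1/\delta .
\]
Let $b(t)$ be $\gamma(t)$ minus the first coordinate of $y(t)$. For small $\delta$, both $b\pm2\varrho$ increase at a rate at least $\kappa_*/2$. So $J$ splits into consecutive, possibly empty, intervals
\[
J_-=\{b\le-2\varrho\},\qquad J_0=\{|b|<2\varrho\},\qquad J_+=\{b\ge2\varrho\}.
\]
If $J_0$ contained some $I_k$, we would have $N_k^{-2}\lesssim r_0/N_k$. This is false for small $\delta$, because $N_k\le\delta$. Thus $\norm u{L^4(J_0)}^4\le2$, and \eqref{flux} gives $\cF(w;J_0)\lesssim1$.

\textit{Away from the center.} For $t\in J_+$ and $|x-y(t)|\le\varrho$, we have $\theta\lesssim(L\varrho)^{-3}\le\eta^2$ if $\delta$ is small. With \eqref{tight} and $\norm{r(t)}2\le\eta$, this gives $\int\theta|w|^2\lesssim\eta^2$ on $J_+$. For an initial segment $I$ of $J_+$ put
\[
Y=\int_I\int\theta|u|^4 .
\]
Weighted boundedness of $P_L$ gives $\int_I\int\theta(|w|^4+|P_LF(u)|^{4/3})\lesssim Y$. Therefore \eqref{flux} yields
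\begin{equation}\label{fluxY}
\cF(w;I)\lesssim\eta^2+Y .
\end{equation}

The function $\theta w$ has frequencies at most $3L$, and
\[
(\ii\partial_t+\kappa\Delta)(\theta w)=\theta P_LF(u)+(-\ii\dot\gamma\phi_L+\kappa\phi_L')w+2\kappa\phi_L\partial_1w .
\]
Given $\Psi$ of unit norm in $L^{4/3}(I)$, let $f$ solve $(\ii\partial_t+\kappa\Delta)f=P_{4L}\Psi$ and vanish at the right endpoint of $I$. By \eqref{str} and \eqref{flux}, $\norm f{X(I)}+\cF(f;I)\lesssim1$. Pair the equation for $\theta w$ with $f$. The terms containing $\phi_L$ or $\phi_L'$ contribute at most $C\cF(w;I)^{1/2}\cF(f;I)^{1/2}$. By duality and \eqref{fluxY},
\[
\norm{\theta w}{L^4(I)}\lesssim\eta+Y^{3/4}+(\eta^2+Y)^{1/2}.
\]

To return to $Y$, use
\[
\theta\lesssim\theta^4+\int_\R\langle Ls\rangle^{-3}\phi_L(x_1-\gamma(t)-s)\dd s .
\]
Every $\gamma+s$ is fast, and $|w|^2\lesssim L^2$. Consequently,
\[
Y\lesssim\norm r{L^4(J)}^4+\norm{\theta w}{L^4(I)}^4+L\Gamma\lesssim\eta^4+Y^2+Y^3 .
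\]
For small $\eta$, continuity in $I$ gives $Y\le1$ on $J_+$. Hence $\cF(w;J_+)\lesssim1$ by \eqref{fluxY}. On $J_-$ the same argument applies with $1-\theta$.
\end{proof}

\subsection{The forced high-frequency wave}
For $d\in\R^2$ put $\ts(t,s)=\sigma(t,s)+\sigma(t,s+d_1)$. As a weight on $\R^2$, it is evaluated at $s=x_1$.

\begin{lemma}\label{lem:forced}
Let $g\in C(J;L^2)\cap L^4(J)$ be scalar, with Fourier support in $\{|\zeta_1|\ge1\}$, and suppose $(\ii\partial_t+\kappa_j\Delta)g=G+\ts^{1/2}H$. Then, uniformly in $d$,
\[
\norm g{X(J)}+\norm{\ts^{1/2}g}{L^2(J)}\lesssim\norm{g(t_*)}2+\norm G{L^{4/3}(J)}+\norm H{L^2(J)} .
\]
\end{lemma}

\begin{proof}
\textit{The weight.} Define
\[
A_0(t,s)=\sup\Bigl\{\int_{\min J}^t\ts(t',\gamma(t'))\dd t':\ \dot\gamma\ge\kappa_*,\ \gamma(t)\le s\Bigr\}.
\]
This function is nondecreasing in $s$, and $0\le A_0\le2\Gamma$. For $h>0$,
\begin{align*}
A_0(t+h,s)&\le A_0(t,s)+h\sup\ts,\\
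A_0(t+h,s+\kappa_*h)&\ge A_0(t,s)+\int_0^h\ts(t+h',s+\kappa_*h')\dd h' .
\end{align*}
For the second inequality, join a competing curve to the indicated segment by an arbitrarily steep piece. It follows that $A=\phi_L*_sA_0$ is bounded and Lipschitz, has frequencies at most $L$, and satisfies
\begin{equation}\label{HJ}
\partial_tA+\kappa_*\partial_sA\ge\phi_L*\ts\gtrsim\ts .
\end{equation}
Moreover, $\partial_sA$ is a nonnegative superposition of translates of $\psi(L\,\cdot)^2$.

\textit{Monotonicity.} Let $g_\pm$ be the parts of $g$ with $\pm\zeta_1>0$. The product of $g_+$ with a translate of $\psi(Lx_1)$ has Fourier support in $\{\zeta_1\ge\frac12\}$. Since $\psi$ is real, Plancherel gives
\[
\int\partial_sA\,\im(\bar g_+\partial_1g_+)\ge\frac12\int\partial_sA\,|g_+|^2 .
\]
Also $Ag_+$ has Fourier support in $\{\zeta_1>0\}$, so the source need not be projected when paired with it. Using \eqref{HJ} and $\kappa_j\ge\kappa_*$, we obtain
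\begin{align*}
\frac{\dd}{\dd t}\int A|g_+|^2
&=\int\Bigl[\partial_tA\,|g_+|^2+2\kappa_j\partial_sA\,\im(\bar g_+\partial_1g_+)+2A\im\bigl(\bar g_+(G+\ts^{1/2}H)\bigr)\Bigr]\\
&\ge c\int\ts|g_+|^2-C\int|g_+|\bigl(|G|+\ts^{1/2}|H|\bigr).
\end{align*}
The integrated inequality is justified by first replacing $g$ by $P_ng$ and letting $n\to\infty$. For $g_-$ we use curves with $\dot\gamma\le-\kappa_*$.

Add these inequalities to the identity for $\norm{g(t)}2^2$. The Hilbert transform is bounded on $L^4$, so $\norm{g_\pm}{L^4(J)}\lesssim\norm g{L^4(J)}$. After absorbing the terms with $H$, we get
\begin{equation}\label{mono}
\norm g{L^\infty(J;L^2)}^2+\norm{\ts^{1/2}g}{L^2(J)}^2\lesssim\norm{g(t_*)}2^2+\norm g{L^4(J)}\norm G{L^{4/3}(J)}+\norm H{L^2(J)}^2 .
\end{equation}

\textit{The $L^4$ norm.} Let $\norm\Psi{L^{4/3}(J)}=1$. Let $f$ solve $(\ii\partial_t+\kappa_j\Delta)f=\mathbf 1_{\{|D_1|\ge1\}}\Psi$ and vanish at the endpoint opposite to $t_*$. This multiplier is bounded on $L^{4/3}$. Thus \eqref{str} and \eqref{mono}, applied to $f$, give $\norm f{X(J)}+\norm{\ts^{1/2}f}{L^2(J)}\lesssim1$. Pairing the equation for $g$ with $f$ gives the required bound for $\norm g{L^4(J)}$. Inserting it in \eqref{mono} completes the proof.
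\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
We have $Q_1=(1-\chi(D_1))+\chi(D_1)(1-\chi(D_2))$, and the two coordinates play the same role. It is thus enough to estimate $h=(1-\chi(D_1))u$, for which $\norm{h(t_*)}2\le\norm{Q_1u(t_*)}2$.

Expand $F(u)=F(w)+F^{(1)}(w,r)+F^{(2)}(w,r)+F(r)$, where $F^{(i)}$ has degree $i$ in $r$. For $L<1/8$, both $F(w)$ and $F^{(1)}(w,r-Q_{1/4}u)$ have frequencies at most $1$. Hence
\[
(\ii\partial_t+\kappa\Delta)h=(1-\chi(D_1))\bigl[F^{(1)}(w,Q_{1/4}u)+F^{(2)}(w,r)+F(r)\bigr].
\]
By \eqref{point}, the first two terms in brackets are bounded by
\[
CL^{1/2}\ts^{1/2}\bigl(|w||Q_{1/4}u|+|r|^2\bigr).
\]
The last bound in \eqref{point} allows us to move $\ts^{1/2}$ past the kernel of $\chi(D_1)$. So Lemma~\ref{lem:forced} applies to each component, with
\[
\norm H{L^2(J)}\lesssim L^{1/2}\bigl(Z_{1/4}(J)+Z_L(J)^2\bigr),\qquad\norm G{L^{4/3}(J)}\lesssim Z_L(J)^3 .
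\]
Finally, \eqref{point} gives
\[
\bigl\||u(t,x+d)||h(t,x)|\bigr\|_{L^2(J)}\lesssim L^{1/2}\norm{\ts^{1/2}h}{L^2(J)}+\eta\norm h{L^4(J)} .
\]
Taking the supremum over $d$ proves \eqref{step}.
\end{proof}

\subsection{Induction on frequency}

\begin{proposition}\label{prop:long}
There are $\delta>0$ and a bounded function $\mathfrak z(\tau)$, tending to zero as $\tau\to0$, such that \eqref{adm} and $\max_JN_k\le\tau N$ imply $Z_N(J)\le\mathfrak z(\tau)$.
\end{proposition}

\begin{proof}
By compactness of $\{u_f:f\in\cK\}$ in $X([0,1])$, we may enlarge $\omega$ so that
\begin{equation}\label{single}
Z_{N'}(I_k)\le\omega(N'/N_k)\qquad\text{for the solution }\cG_{\xi_k}u .
\end{equation}
Call $(u,J,N)$ admissible if \eqref{adm} holds, with $\delta\ll L$ to be chosen.

Let $\mu\in\{1/4,L\}$. A greedy subdivision splits $J$ into $O(1/\mu)$ windows $J'$, each of which is a single $I_k$ or has $K(J')\le c\delta\mu N$. Let $\xi'$ be the first of the $\xi_k$ in $J'$. For small $c$, \eqref{par} shows that $(\cG_{\xi'}u,J',\mu N/4)$ is admissible in the second case.

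Since $|\xi'|\ll\mu N$, the function $\cG_{\xi'}Q_{\mu N}u$ is obtained from $Q_{\mu N/4}\cG_{\xi'}u$ by convolution with measures of bounded total variation. Suppose that all the quantities $Z_{\mu N/4}(J')$, computed for $\cG_{\xi'}u$, are at most $b$. Then $Z_{\mu N}(J)\lesssim b/\mu$. If $b\ll\eta L$, then \eqref{step} and \eqref{tight} give
\[
Z_N(J)\le C_1\bigl(\omega(c/\tau)+L^{1/2}b+L^{-2}b^2\bigr),\qquad\tau=\max_JN_k/N\le\delta,
\]
with $C_1$ and $c$ independent of $L$. Fix $L$ and then $b_0>0$ so that
\begin{equation}\label{rec}
Z_N(J)\le C_1\omega(c/\tau)+b/2\qquad\text{whenever }b\le b_0 .
\end{equation}
Then fix $\delta$ so small that $C_1\omega(c/\delta)\le b_0/2$ and $\omega(L/(4\delta))\le b_0$.

We claim that $Z_N(J)\le b_0$ for all admissible triples with $N\le2^n\min_JN_k$. There are no such triples if $2^n\delta<1$. The step from $n-1$ to $n$ follows from \eqref{single} and \eqref{rec}. Thus the claim holds for every $n$.

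Let $\mathfrak z(\tau)\le b_0$ be the supremum of $Z_N(J)$ over admissible triples with $\max_JN_k\le\tau N$. For $\tau\le\delta$, \eqref{single} and \eqref{rec} give
\[
\mathfrak z(\tau)\le C_1\omega(c/\tau)+\tfrac12\max\bigl\{\mathfrak z(4\tau/L),\ \omega(L/(4\tau))\bigr\}.
\]
Taking upper limits as $\tau\to0$ shows that $\mathfrak z(\tau)\to0$.
\end{proof}

\section{Exclusion of the minimal solution}\label{sec:rigid}

From now on, $u$ is the solution from Proposition~\ref{prop:min} with $N_k\le1$ for $k\ge0$.

\subsection{Summable frequency scales}
Suppose $\sum_{k\ge0}N_k<\infty$. Then $N_k\to0$, and $\xi_k$ converges by \eqref{par}. After a boost in the resonant case, $\xi_k\to0$. By \eqref{tight},
\begin{equation}\label{vanish}
\norm{Q_Nu(t_k)}2\to0\quad(k\to\infty)\qquad\text{for every }N>0 .
\end{equation}
Proposition~\ref{prop:long} shows that $Z_N:=\sup_kZ_N([0,t_k])$ tends to zero as $N\to\infty$.

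Choose $L\le L_0$ with $C_0L^{1/2}\le1/32$. Apply \eqref{step} on $[0,t_k]$ with $t_*=t_k$, and let $k\to\infty$. For all $N$ so large that also $C_0Z_{LN}\le L^2/2$, we obtain
\[
N^2Z_N\le\tfrac12(N/4)^2Z_{N/4}+\tfrac12(LN)^2Z_{LN}.
\]
By iteration, $N^2Z_N$ is bounded for large $N$. Hence $u(t)$ is bounded in $H^{3/2}$ for $t\ge0$. With \eqref{vanish}, this gives $\norm{\nabla u(t_k)}2\to0$. The Gagliardo--Nirenberg inequality now gives $E(u(t_k))\to0$. Since $E$ is conserved and $W\ge0$, we get $u=0$, a contradiction.

We may therefore assume $\sum_{k\ge0}N_k=\infty$.

\subsection{A virial identity with slowly varying radius}
After a boost in the resonant case, $\xi_0=0$. Let $J=[0,t_{k_*}]$ and $K=K(J)$. All $o(\cdot)$ terms refer to $k_*\to\infty$. By \eqref{par}, $|\xi_k|\lesssim K$ for $0\le k\le k_*$. Take $N=CK$, with $C$ fixed so large that Proposition~\ref{prop:long} applies at $N'=N/100$. Then $Z_{N'}(J)=o(1)$. Put
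\[
w=P_Nu,\qquad\cR=P_NF(u)-F(w),\qquad p=\sum_j\im(\bar w_j\nabla w_j).
\]
Thus $(\ii\partial_t+\kappa\Delta)w=F(w)+\cR$ and $\sup_J\norm{w-u}2=o(1)$. By \eqref{tight}, for $k\in\{0,k_*\}$,
\begin{equation}\label{bdry}
\sum_j\norm{(\nabla-\ii\xi_k/\kappa_j)w_j(t_k)}2\lesssim\sqrt N+N\omega(\sqrt N)=o(K).
\end{equation}

The following lemma is a variant of \cite[Lemma~3.2]{Wang}.

\begin{lemma}\label{lem:comm}
There is $D(t)\ge0$ with $\int_JD\dd t=o(1)$ such that, for all $j$ and all $b\in L^\infty(\R^2)$ with frequencies at most $N'$,
\[
N\Bigl|\int b\,\bar w_j\cR_j\Bigr|+\Bigl|\int b\,\bar\cR_j\nabla w_j\Bigr|+\Bigl|\int b\,\bar w_j\nabla\cR_j\Bigr|\le N\norm b\infty D(t).
\]
\end{lemma}

\begin{proof}
Each integral is a finite sum of quadrilinear forms in $u$ and $\bar u$. Write $u=P_{N'}u+Q_{N'}u$ in all four slots. Consider a term with at most one factor $Q_{N'}u$. Integration in $x$ restricts all four frequencies to $[-7N',7N']^2$, where the symbol of $\cR$ vanishes. So such terms are zero.

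In the other terms, expand the kernels of the projections and of $N^{-1}\nabla P_N$. After division by $N\norm b\infty$, each term is bounded by an integral, against a measure of bounded mass independent of $b$, of the quantities
\[
\int|u(t,x+d^1)|\,|Q_{N'}u(t,x+d^2)|\,|u(t,x+d^3)|\,|Q_{N'}u(t,x+d^4)|\dd x .
\]
Let $D(t)$ be the sum of these bounds. Cauchy--Schwarz gives $\int_JD\lesssim Z_{N'}(J)^2$.
\end{proof}

We next cut off the short peaks of $N_k$, in the spirit of~\cite{DodsonF}. Fix a large integer $\lambda$ and put $n=\lambda^3$. A \emph{block} is a set of $n$ consecutive nonnegative integers. Define
\[
\tN_k=\max_{\text{blocks }B\ni k}\ \min_{i\in B}N_i,\qquad\tK=\sum_{0\le k<k_*}\tN_k .
\]

\begin{lemma}\label{lem:smooth}
We have $C^{-n}N_k\le\tN_k\le N_k$. If $\tN_{k+1}\ne\tN_k$, then $\tN_{k+1}\sim\tN_k\sim N_k$, with constants independent of $n$. Moreover,
\begin{equation}\label{TV}
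\sum_{0\le k<k_*}|\tN_{k+1}-\tN_k|\lesssim\tK/n+1 .
\end{equation}
\end{lemma}

\begin{proof}
The first statement follows from \eqref{par}. Suppose $\tN_{k+1}>\tN_k$. The optimal block for $k+1$ cannot contain $k$, so it is $[k+1,k+n]$. Comparison with $[k,k+n-1]$ shows that $N_k\le\tN_k$. Hence $N_k=\tN_k<\tN_{k+1}\le N_{k+1}\lesssim N_k$. The opposite case is symmetric.

For $0<s<1$, the set $\{k:\tN_k>s\}$ is a union of blocks. Its indicator therefore has at most $\frac2n\#\{k\le k_*:\tN_k>s\}+2$ jumps in $[0,k_*]$. Integration in $s$ gives \eqref{TV}.
\end{proof}

Let $R(t)$ be piecewise linear with $R(t_k)=\lambda/\tN_k$. On $I_k$ we have $R\sim\lambda/\tN_k\ge\lambda/N_k$. Lemma~\ref{lem:smooth} gives
\[
\int_{I_k}\frac{\dot R^2}R\dd t\lesssim\lambda|\tN_{k+1}-\tN_k|,\qquad\int_{I_k}R^{-3}\dd t\lesssim\frac{\tN_k}{\lambda^3}.
\]
Since $K\le C^n\tK$ and $K\to\infty$, we can choose $k_*$ so large, depending on $\lambda$, that the left side of \eqref{bdry} is at most $\tK/\lambda^2$ and
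\begin{equation}\label{errors}
\int_J\mathrm{Err}\dd t\lesssim\frac{\tK}{\lambda^2},\qquad\mathrm{Err}(t):=\frac{\dot R^2}R+R^{-3}+ND(t).
\end{equation}

Take an even Schwartz function $\varphi\ge0$ on $\R^2$, with integral one and frequencies at most $1$. Let $a=\langle\cdot\rangle*\varphi$. Then $\nabla a$ is odd and bounded, as bounded are all its derivatives, and $D^2a$ is positive definite. For $f,g\in\C^2$ put
\[
\cH(f,g)=\re\bigl(\bar f\cdot D^2a(z)g\bigr),\qquad\cH(f)=\cH(f,f),\qquad z=\frac{x-y}{R(t)} .
\]
The Hessian of $\langle\cdot\rangle$ has norm at most one, and at the point $z'$ it takes a value at most one on the vector $z'$. Writing $z=(z-z'')+z''$ in the convolution, we obtain $\cH(z)\lesssim1$.

The identities $\re\sum_j\bar w_jF_j(w)=2W(w)$ and $\nabla W(w)=2\re\sum_j\overline{F_j(w)}\nabla w_j$ give the momentum law
\begin{equation}\label{mom}
\begin{split}
\partial_tp={}&\sum_j\kappa_j\Bigl[\tfrac12\nabla\Delta|w_j|^2-2\operatorname{div}\re(\nabla\bar w_j\otimes\nabla w_j)\Bigr]-\nabla W(w)\\
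&+\re\sum_j(\bar\cR_j\nabla w_j-\bar w_j\nabla\cR_j).
\end{split}
\end{equation}
Define
\[
\Phi(t,y)=\int\nabla a(z)\cdot p(t,x)\dd x .
\]
The weight has frequencies at most $1/R\le N'$, so Lemma~\ref{lem:comm} applies. The potential contributes $R^{-1}\int\Delta a(z)W(w)\ge0$ to $\partial_t\Phi$. Therefore, uniformly in $y$,
\begin{equation}\label{vir}
\begin{split}
\partial_t\Phi&\ge\frac1R\int\Bigl[2\sum_j\kappa_j\cH(\nabla w_j)-\dot R\,\cH(z,p)\Bigr]\dd x-C\,\mathrm{Err},\\
\nabla_y\Phi&=-\frac1R\int D^2a(z)\,p\dd x .
\end{split}
\end{equation}

\subsection{The resonant case}
Let $W$ be resonant, and put $\rho=\sum_j|w_j|^2/\kappa_j$. Differentiating \eqref{charge} with $q_j=1/\kappa_j$ gives $\im\sum_j\kappa_j^{-1}\bar w_jF_j(w)=0$. Hence
\[
\partial_t\rho+2\operatorname{div}p=2\im\sum_j\kappa_j^{-1}\bar w_j\cR_j .
\]
Consider the interaction functional $\mathcal M(t)=\int\Phi(t,y)\rho(t,y)\dd y$; compare~\cite{CKSTT,DodsonF}. The function $\Phi(t,\cdot)$ has frequencies at most $N'$ and is $O(N)$. By \eqref{vir} and Lemma~\ref{lem:comm},
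\begin{multline*}
\dot{\mathcal M}\ge\frac1R\iint\Bigl[2\sum_j\kappa_j\cH(\nabla w_j(x))\rho(y)-2\cH(p(x),p(y))\\
-\dot R\,\cH(z,p(x))\rho(y)\Bigr]\dd x\dd y-C\,\mathrm{Err}.
\end{multline*}
Put $B_{jl}=\kappa_j\nabla w_j(x)w_l(y)-\kappa_lw_j(x)\nabla w_l(y)$. Direct expansion gives
\begin{align*}
\sum_{j,l}\frac{\cH(B_{jl})}{\kappa_j\kappa_l}
&=\sum_j\kappa_j\bigl[\cH(\nabla w_j(x))\rho(y)+\rho(x)\cH(\nabla w_j(y))\bigr]\\
&\qquad-2\cH(p(x),p(y))-\tfrac12\cH\bigl(\nabla|w|^2(x),\nabla|w|^2(y)\bigr),\\
\sum_{j,l}\frac{\im\bigl(\overline{w_j(x)w_l(y)}B_{jl}\bigr)}{\kappa_j\kappa_l}&=p(x)\rho(y)-\rho(x)p(y).
\end{align*}
After two integrations by parts, the term with $\nabla|w|^2$ has integral $O(R^{-2})$. The vector $D^2a(z)z$ is odd in $z$. So the second identity, Cauchy--Schwarz and $\cH(z)\lesssim1$ absorb the term with $\dot R$, at the cost $C\dot R^2/R$. We conclude that
\begin{equation}\label{inter}
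\dot{\mathcal M}\ge\frac cR\sum_j\iint\cH(B_{jj})\dd x\dd y-C\,\mathrm{Err}.
\end{equation}

We claim that
\[
\int_{I_k}\iint_{|x-y|\le\lambda/N_k}\sum_j|B_{jj}|^2\dd x\dd y\dd t\gtrsim1
\]
once $\lambda$ is large and $\sup_J\norm{w-u}2$ is small. This quantity is invariant under the symmetries. If the claim failed, compactness would give $f\in\cK$ such that $v=u_f$ satisfies $(\nabla_x-\nabla_y)[v_j(t,x)v_j(t,y)]=0$ in distributions, for all $j$ and $0<t<1$. A function in $L^2(\R^4)$ that is constant in one direction vanishes. Thus $f=0$, which is impossible.

Since $\nabla a$ is odd, we may replace $p$ by $p-\xi_k\rho$ in $\mathcal M(t_k)$. So \eqref{bdry} controls $\mathcal M$ at both endpoints of $J$. Integrating \eqref{inter} and using \eqref{errors}, we get $\tK/\lambda\lesssim\tK/\lambda^2$. This is a contradiction for large $\lambda$.

\subsection{The nonresonant case}
Now $\xi_k=0$ for all $k$. We first use \eqref{vir} to gain a derivative.

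\begin{lemma}\label{lem:energy}
There is a constant $C_2$ such that, for every $\ell\ge1$, some solution $U$ with datum in $\cB\cap H^1$ has $E(U)=1$ and $t_\ell\le C_2\ell$.
\end{lemma}

\begin{proof}
Evaluate \eqref{vir} along $y=y(t)$. By Cauchy--Schwarz for $\cH$,
\[
\Bigl|\int\cH(\dot Rz+\dot y,p)\dd x\Bigr|\le\sum_j\kappa_j\int\cH(\nabla w_j)\dd x+C(\dot R^2+|\dot y|^2).
\]
Hence
\[
\frac{\dd}{\dd t}\Phi(t,y(t))\ge\frac1R\sum_j\kappa_j\int\cH(\nabla w_j)\dd x-C\frac{|\dot y|^2}R-C\,\mathrm{Err}.
\]
By \eqref{tight}, $\int_{I_k}|\dot y|^2/R\lesssim\tN_k/\lambda$. Integrate over $J$ and use \eqref{bdry} and \eqref{errors}. This gives
\begin{equation}\label{avE}
\sum_{0\le k<k_*}\tN_k\mathcal E_k\lesssim\tK,\qquad\mathcal E_k:=\int_{I_k}\int_{|x-y(t)|\le\lambda/N_k}|\nabla w|^2\dd x\dd t,
\end{equation}
with a constant independent of $\lambda$.

Fix $\ell$, and put $\underline N_k=\min_{0\le i<\ell}\tN_{k+i}$. By \eqref{TV}, for $\lambda$ and then $k_*$ large,
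\[
\sum_{0\le k\le k_*-\ell}\underline N_k\ge\tK-\ell-C\ell(\tK/n+1)\ge\tK/2 .
\]
On the other hand, \eqref{avE} gives
\[
\sum_{0\le k\le k_*-\ell}\underline N_k\sum_{0\le i<\ell}\mathcal E_{k+i}\lesssim\ell\tK .
\]
So some $k=k(\lambda)$ satisfies $\sum_{0\le i<\ell}\mathcal E_{k+i}\lesssim\ell$.

Let $\lambda\to\infty$, choosing $k_*$ so that $N\ge\lambda$. Along a subsequence, the normalized data at $t_{k(\lambda)}$ converge to some $f\in\cK$. By Lemma~\ref{lem:local}(b), the normalized solutions converge to $U=u_f$ on its first $\ell$ intervals. So do their truncations, because $N/N_k\ge\lambda$. The $\mathcal E_k$ are scale invariant, and by \eqref{par} the normalized balls in \eqref{avE} exhaust $\R^2$. Weak lower semicontinuity yields
\[
\int_0^{t_\ell}\norm{\nabla U(t)}2^2\dd t\lesssim\ell,
\]
where $t_\ell$ now refers to $U$. Thus $U(t)\in H^1$ at some time, and then at all times by Lemma~\ref{lem:local}(c). Since $W\ge0$ and $\norm{U(t)}2^2\le M_c$, the Gagliardo--Nirenberg inequality gives $\norm{\nabla U(t)}2^2\sim E(U)$. Therefore $E(U)t_\ell\lesssim\ell$. Rescaling to $E(U)=1$ finishes the proof.
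\end{proof}

Take $U$ as in Lemma~\ref{lem:energy}. The symbols $I_k$, $N_k$, $y(t)$ and $p$ now refer to $U$, with no truncation. We have $\norm{\nabla U(t)}2\sim1$. By compactness $\inf_{f\in\cK}\norm{\nabla f}2>0$, so $N_k\lesssim1$.

Following~\cite{Pau}, choose a unit vector $\be$ with $\be\cdot\mathcal P(U)=0$. For a constant $R\ge1$ put
\[
s=\frac{(x-y(t))\cdot\be}R,\qquad V(t)=\int\arctan(s)\,p\cdot\be\dd x .
\]
Then $|V|\lesssim1$. The law \eqref{mom} with $\cR=0$, which holds for $H^1$ solutions by approximation, gives
\begin{equation}\label{orth}
R\dot V\ge2\kappa_*\int\frac{|\partial_\be U|^2}{1+s^2}\dd x-|\dot y|\,\Bigl|\int\frac{p\cdot\be}{1+s^2}\dd x\Bigr|-CR^{-2}.
\end{equation}
Since $\int p\cdot\be\dd x=0$, we may replace $1/(1+s^2)$ by $s^2/(1+s^2)$ in the second integral. Split that integral at $|x-y(t)|=R^{3/4}$ and use \eqref{tight}. On $I_k$, the second term in \eqref{orth} is then bounded in absolute value by
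\[
CN_k\bigl(R^{-1/2}+\omega(R^{3/4}N_k)\bigr)\lesssim R^{-1/2}+\omega(R^{1/4}).
\]
For the last step, distinguish $N_k\le R^{-1/2}$ from $N_k>R^{-1/2}$.

A nonzero $L^2$ function cannot satisfy $\partial_\be v=0$. Compactness and lower semicontinuity therefore give $R_0$ such that
\[
\int_0^1\int_{|x|\le R_0}|\partial_\be u_f|^2\dd x\dd t\gtrsim1\qquad(f\in\cK,\ |\be|=1).
\]
At least $\ell/2$ of the intervals $I_0,\dots,I_{\ell-1}$ have length at most $2C_2$. If $R$ is large, independently of $\ell$, the first term in \eqref{orth} has integral $\gtrsim1$ on each of them. Integrating \eqref{orth} over $[0,t_\ell]$, we obtain
\[
\ell\lesssim R+\bigl(R^{-1/2}+\omega(R^{1/4})\bigr)\ell .
\]
Fix $R$ so that the last term can be absorbed, and let $\ell\to\infty$. This contradiction shows that \eqref{hyp} is impossible.

\section{Global existence and scattering}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
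Since \eqref{hyp} is impossible, $\Lambda$ is finite everywhere for every resonant $W\ge0$. For general $W\ge0$, this applies to $W^\sharp$. The impossibility of \eqref{hyp} then shows that $M_c=\infty$ for $W$ as well. Exhausting $I$ by compact intervals gives the spacetime bound. With Lemma~\ref{lem:local}(a), it shows that (i) implies (ii). The converse follows from the unitarity of $S(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Differentiating \eqref{charge} gives $\im\sum_jq_j\bar z_jF_j(z)=0$. Hence $\sum_jq_j\norm{u_j(t)}2^2$ is constant, and $\sup_t\norm{u(t)}2\le C_q\norm{u_0}2$. If $W\ge0$, Theorem~\ref{thm:main} and Lemma~\ref{lem:local} give all the assertions.

Suppose $W(z)<0$. Take a real nonzero $\phi\in C_c^\infty$ and $u_0=b\phi z$, with $b$ so large that $E(u_0)<0$. If the solution scattered in one direction, its $L^4$ norm on that half-line would be finite. Then $\norm{u(\tau_n)}{L^4(\R^2)}\to0$ along some sequence of times. Conservation of energy would give $E(u_0)\ge\lim_n\int W(u(\tau_n))=0$, a contradiction.
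\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (a), take $W=\frac12\sum\beta_{jl}|z_j|^2|z_l|^2$ and $q_j=1$. For (b), put $(z_1,z_2)=(u,\sqrt\nu\,v)$, $\kappa=\operatorname{diag}(1,1/\nu)$ and
\[
W=\tfrac1{18}|u|^4+\tfrac92|v|^4+2|u|^2|v|^2+\tfrac29\re(\bar u^3v).
\]
This form satisfies \eqref{charge} with $q=(1,3)$. It is nonnegative because $\frac29|u|^3|v|\le\frac1{18}|u|^4+\frac29|u|^2|v|^2$. Theorem~\ref{thm:mass} applies in both cases.
\end{proof}

\end{document}
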